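\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Arg}{\operatorname{Arg}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\half}{\tfrac12}

\begin{document}
\title{Logarithmic rigidity of random lozenge tilings and Young tableaux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider uniformly random lozenge tilings of a trapezoid with $N$ rows and an arbitrary set of dents on its long side, or equivalently Gelfand--Tsetlin patterns with an arbitrary top row. With high probability, the height function is within $C\log N$ of the limit shape at every point. The constant is absolute, nothing is assumed about the boundary, and the order $\log N$ cannot be improved. We deduce that all level curves of a uniformly random standard Young tableau, of any shape with $m$ boxes, are within $C\log m$ of Biane's limit curves. The proof rests on a discrete stochastic Hamilton--Jacobi equation for the logarithmic potential of a row, which we follow along random characteristics aimed at a fixed endpoint.
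\end{abstract}

\maketitle

\section{Introduction}
Remove $N$ unit triangles from the long side of a trapezoid of height $N$ on the triangular lattice, and tile the rest by lozenges, uniformly at random. The vertical lozenges on the $n$-th horizontal line have centers forming a set $X^n\subset\Z+\frac{n+1}2$ of $n$ points. Consecutive rows interlace, written $X^{n-1}\prec X^n$: exactly one point of $X^{n-1}$ lies between any two neighboring points of $X^n$. The tiling is thus a uniformly random Gelfand--Tsetlin pattern, whose top row $X^N$ is given by the dents. Read downwards, its rows form the Markov chain
\begin{align}\label{eq:chain}
\PP[X^{n-1}=X'\mid X^n=X]=(n-1)!\,\frac{V(X')}{V(X)}\,\mathbf 1_{\{X'\prec X\}}\,,
\end{align}
where $V$ is the Vandermonde determinant. Hexagons are a special case. The same chain describes the restriction of irreducible representations of $U(N)$ to smaller unitary groups.

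The height function of a large random tiling has a limit shape \cite{CKP}, governed by a complex Burgers equation \cite{KO}. For trapezoids it was computed by Petrov \cite{Pe1}, Bufetov and Gorin \cite{BG1}, and Duse and Metcalfe \cite{DM}. The fluctuations converge to a Gaussian free field for polygonal trapezoids \cite{Pe2}, and for general top rows after testing against polynomials \cite{BG2}. This suggests that the largest deviation from the limit shape has order $\log N$. For continuous log-gases and Wigner matrices, rigidity of this order is known \cite{BMP,BLZ}.

For tilings, the bounds that we know of are weaker. The martingale argument of Cohn, Elkies and Propp \cite{CEP} applies to every boundary, and gives concentration about the mean on the scale $\sqrt N$. Huang \cite{Hu} and Aggarwal and Huang \cite{AH} proved the bound $N^\varepsilon$ for certain strip domains and polygons, under assumptions on the limit shape and its frozen boundary. For standard Young tableaux, Biane \cite{Bi98} found the limit curves of balanced shapes, and \'Sniady \cite{Sn} their global fluctuations. Pittel and Romik \cite{PR} treated rectangles, with a polynomial rate for squares. See \cite{BBFM} for local limits.

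We prove the logarithmic bound for all trapezoids and for standard tableaux of all shapes. It holds uniformly through liquid regions, frozen regions, edges and cusps, and for top rows with structure on every scale.

The method comes from Yu's work on Siegel Brownian motion \cite{Yu}. Earlier dynamical proofs of rigidity, such as \cite{HL}, follow the resolvent along characteristics. Yu follows its primitive, the logarithmic potential, which solves a stochastic Hamilton--Jacobi equation. By a Ward estimate, the drift error and the quadratic variation are both bounded by the logarithmic derivative of the height of a random characteristic. They therefore add up to $O(\log N)$, with no stability analysis.

In \cite{Yu} time is continuous and the Hamiltonian is quadratic, so averaging the random and limiting velocities linearizes the equation. Here time is discrete, all particles jump together, and the Hamiltonian $\log(2\sinh(p/2))$ is singular at $p=0$. Two ingredients deal with this. The first is an exact second moment identity for \eqref{eq:chain}, which plays the role of the Ward estimate. The second is a different choice of characteristic. We fix its endpoint, and at each step we draw it again from the current row. The action is stationary, so moving the foot of the characteristic costs only a second order term. The resulting process is adapted, and no grid of starting points is needed. Restarting the limit equation from the current configuration also appears in \cite{Hu}, where it serves to construct an approximating Markov chain.

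\subsection{Main results}
Throughout, $C$ denotes an absolute constant whose value may change.

A \emph{profile} of mass $n>0$ is a compactly supported measurable function $\rho:\R\to[0,1]$ with $\int\rho=n$. For $z$ in the upper half-plane $\C^+$, set
\begin{align}
S_\rho(z)=\int\log(z-x)\rho(x)\,\dd x\,,\qquad p_\rho=S_\rho'\,,\qquad \theta_\rho=-\Im p_\rho\in(0,\pi)\,.
\end{align}
Thus $\theta_\rho/\pi$ is the density smoothed on the scale $\Im z$. We also set
\begin{align}
H(p)=\log\big(2\sinh\tfrac p2\big)\,,\qquad v_\rho=H'(p_\rho)=\half\coth\tfrac{p_\rho}2\,.
\end{align}
All logarithms are principal. The row $X^n$ has the profile and height function
\begin{align}
\rho_n=\sum_{x\in X^n}\mathbf 1_{[x-\frac12,x+\frac12]}\,,\qquad h(n,x)=\int_x^\infty\rho_n\,.
\end{align}
We write $S_n,p_n,\theta_n,v_n$ for the functions attached to $\rho_n$.

The limit shape solves $\partial_tS=H(\partial_zS)$, up to a real constant. By Lemma~\ref{lem:flow} below, for $0\le t<n$ a profile $\rho$ of mass $n$ evolves into a profile $T_t\rho$ of mass $n-t$, determined by
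\begin{align}\label{eq:char}
p_{T_t\rho}(z)=p_\rho(\xi)\,,\qquad \xi=z+t\,v_\rho(\xi)\,,\qquad z,\xi\in\C^+.
\end{align}
We put $\rho_k^\infty=T_{N-k}\rho_N$ and $h_\infty(k,x)=\int_x^\infty\rho_k^\infty$, and write $S_k^\infty,p_k^\infty,\theta_k^\infty$ for the attached functions. This $h_\infty$ is the usual limit shape with the given boundary values; see Section~\ref{sec:refine}.

\begin{theorem}\label{thm:height}
There is an absolute constant $C$ such that, for every $N\ge2$, every top row $X^N$ and every $s\ge0$,
\begin{align}
\PP\Big[\max_{1\le k\le N}\ \sup_{x\in\R}\,|h(k,x)-h_\infty(k,x)|>C(\log N+s)\Big]\le e^{-s}\,.
\end{align}
\end{theorem}

We derive it from an estimate on $\Delta_k=S_k-S_k^\infty$. After an integer translation, we may write
\begin{align}\label{eq:partition}
X^n=\big\{\mu^n_i+\tfrac{n+1}2-i:\ 1\le i\le n\big\}\,,
\end{align}
where $\mu^1\subseteq\dots\subseteq\mu^N=\lambda$ are partitions. Then $\mu^n$ is the shape filled by the entries at most $n$ in a uniformly random semistandard tableau of shape $\lambda$ with entries in $\{1,\dots,N\}$. Let $m=|\lambda|$. For a fixed level $k<N$, set
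\begin{align}
a_n=\min\Big\{\frac1{n-k},\frac{2m+1}n\Big\}\,,\qquad \Lambda_k=\sum_{n=k+1}^Na_n\,.
\end{align}
Splitting the sum at $n-k=k/(2m+1)$ gives the second of the two bounds
\begin{align}\label{eq:Lambda}
\Lambda_k\le1+\log N\,,\qquad \Lambda_k\le 2+\log\frac{(2m+1)N}k\,.
\end{align}

\begin{theorem}\label{thm:Delta}
There are absolute constants $C$ and $M_1\geq1$ with the following property. If $1\le k<N$, $s\ge M_1$ and $z\in\C^+$ satisfies $\Im z\cdot\sin\theta_k^\infty(z)\ge2s$, then
\begin{align}
\PP\big[|\Im\Delta_k(z)|>s\big]\le4e^{C\Lambda_k-s}\,.
\end{align}
\end{theorem}

The hypothesis says that the limit shape has many particles and many holes at the location and scale of $z$.

Theorem~\ref{thm:height} also locates individual particles and gives a local law. Let $x_i^k$ be the $i$-th point of $X^k$ from the right.

\begin{corollary}\label{cor:index}
Let $D\ge1$. With probability at least $1-N^{-D}$, for all $i\le k\le N$ and all $z\in\C^+$,
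\begin{align}
|h_\infty(k,x_i^k)-i|\le CD\log N\,,\qquad |p_k(z)-p_k^\infty(z)|\le\frac{CD\log N}{\Im z}\,.
\end{align}
\end{corollary}

We turn to standard tableaux. The boundary of a partition $\mu$, drawn in the Russian convention, is the graph of $|c|+2\sigma_\mu(c)$, where
\begin{align}
\sigma_\mu(c)=\sum_{(i,j)\in\mu}\big(1-|c-(j-i)|\big)_+\,.
\end{align}
A compactly supported Lipschitz function $\sigma$ is determined by
\begin{align}
G_\sigma(\zeta)=\frac1\zeta\exp\int\frac{\sigma'(c)}{c-\zeta}\,\dd c\,.
\end{align}
For a partition $\lambda$, the function $G=G_{\sigma_\lambda}$ is the Cauchy transform of Kerov's transition measure. For $0<\tau\le1$, Biane's curve $\sigma_\tau$ is defined by
\begin{align}\label{eq:biane}
G_{\sigma_\tau}\Big(\omega-\frac{1-\tau}{G(\omega)}\Big)=\frac{G(\omega)}\tau\qquad\text{for large }\omega\,.
\end{align}
Equivalently, the $r$-th free cumulant of the transition measure is multiplied by $\tau^{r-1}$. The existence of $\sigma_\tau$ is also part of our proof.

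\begin{theorem}\label{thm:syt}
Let $\lambda$ be any partition of $m\ge2$. Let $\lambda^{(j)}$ be the shape filled by $1,\dots,j$ in a uniformly random standard tableau of shape $\lambda$. There is an absolute constant $C$ such that, for all $s\ge0$,
\begin{align}
\PP\Big[\max_{1\le j\le m}\ \sup_{c\in\R}\,|\sigma_{\lambda^{(j)}}(c)-\sigma_{j/m}(c)|>C(\log m+s)\Big]\le e^{-s}\,.
\end{align}
\end{theorem}

For a balanced shape rescaled to unit area, this is the uniform rate $\log m/\sqrt m$ in Biane's theorem on restrictions of representations of the symmetric group.

A top row made of two blocks of consecutive points gives a hexagon. This example shows that the order in Theorem~\ref{thm:height} is correct.

\begin{proposition}\label{prop:sharp}
There are $c>0$ and hexagonal top rows with $N=2n$ such that $\PP[\sup_x|h(n,x)-h_\infty(n,x)|\ge c\log N]\to1$ as $n\to\infty$.
\end{proposition}

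Our results have the following limits. They concern trapezoids, and the logarithmic bound for general simply connected domains is not proved here. They do not identify the constant, and they do not exclude $O(\log N)$ stray particles in a frozen region. We prove no lower bound in Theorem~\ref{thm:syt}.

\subsection{Organization of this paper}
Section~\ref{sec:pre} sets up the characteristics, the Ward estimates and the discrete Hamilton--Jacobi equation. In Section~\ref{sec:apriori} we estimate one step of the chain, sum the steps up to a stopping time, and remove the smoothing. This proves Theorems~\ref{thm:Delta} and~\ref{thm:height}. Section~\ref{sec:syt} obtains Theorem~\ref{thm:syt} by letting $N\to\infty$ with $\lambda$ fixed. The appendix contains the proofs of two lemmas and of Proposition~\ref{prop:sharp}.

\section{Notation and preliminaries}\label{sec:pre}
Let $\Sigma=\{p=a-\ii\theta:a\in\R,\ 0<\theta<\pi\}$. For every profile, $p_\rho$ maps $\C^+$ into $\Sigma$. On $\Sigma$ we have $\Im\sinh(p/2)<0$, so $H$ is holomorphic there and $-\pi<\Im H<0$. The Lagrangian is
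\begin{align}
L(p)=H(p)-pH'(p)\,.
\end{align}
We write $\E_n$ for expectation conditional on $X^N,\dots,X^n$.

\subsection{Method of characteristics}
\begin{lemma}\label{lem:flow}
Let $\rho$ be a profile of mass $n$, and let $0\le t<n$. For each $z\in\C^+$ the equation $\xi=z+tv_\rho(\xi)$ has exactly one solution $\xi\in\C^+$. There is a profile $T_t\rho$ of mass $n-t$ satisfying \eqref{eq:char}, and
\begin{align}\label{eq:action}
\Im S_{T_t\rho}(z)=\Im\big[S_\rho(\xi)+tL(p_\rho(\xi))\big]\,.
\end{align}
Moreover, for every $\xi\in\C^+$,
\begin{align}\label{eq:vmass}
\frac{\Im v_\rho(\xi)}{\Im\xi}\le\frac1n+\frac1{(\Im\xi)^2}\Big(\frac1{n^2}\int x^2\rho(x)\,\dd x-\frac n{12}\Big)\,.
\end{align}
\end{lemma}

We call $\xi$ the \emph{foot} of the characteristic ending at $z$. The equation for $\xi$ is a rescaled form of Biane's subordination equation \cite{Bi97}. The action in \eqref{eq:action} is the one used in the saddle point analysis of \cite{Pe1,DM}. We give the proof in Section~\ref{pf:flow}.

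\subsection{Ward type estimates}
For $p=a-\ii\theta\in\Sigma$ we have
\begin{align}
H'(p)=\frac{\sinh a+\ii\sin\theta}{2(\cosh a-\cos\theta)}\,,\qquad H''(p)=\frac14-H'(p)^2=\frac{-1}{4\sinh^2(p/2)}\,.
\end{align}
Since $|4\sinh^2(p/2)|=2(\cosh a-\cos\theta)$ and $4|H'|^2=\frac{\cosh a+\cos\theta}{\cosh a-\cos\theta}$, it follows that
\begin{align}\label{eq:ward}
\Im H'(p)=|H''(p)|\sin\theta\,,\qquad |H'(p)|\le\frac1{\sin\theta}\,.
\end{align}
Give $\C^+$ and $\Sigma$ their hyperbolic metrics $|\dd z|/\Im z$ and $|\dd p|/\sin\theta$. The map $H'=\frac12(e^p+1)/(e^p-1)$ is a conformal bijection from $\Sigma$ to $\C^+$.

\begin{lemma}\label{lem:ward}
On $\Sigma$, the functions $\log\sin\theta$ and $\log\Im H'$ are $1$-Lipschitz for the hyperbolic metric, and $\log|H''|$ is $2$-Lipschitz. For every profile $\rho$, the functions $\log\sin\theta_\rho$ and $\log\Im v_\rho$ are $1$-Lipschitz on $\C^+$ for the hyperbolic metric, and
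\begin{align}
|p_\rho'(z)|\le\frac{\sin\theta_\rho(z)}{\Im z}\,,\qquad |v_\rho'(z)|\le\frac{\Im v_\rho(z)}{\Im z}\,.
\end{align}
\end{lemma}
\begin{proof}
We have $|\dd\log\sin\theta|\le|\dd p|/\sin\theta$, and $H'$ is an isometry. Together with \eqref{eq:ward}, this proves the first sentence. The rest is the Schwarz--Pick lemma for $p_\rho$ and $v_\rho$.
\end{proof}

The disc $|w-z|\le\frac12\Im z$ lies within hyperbolic distance $1$ of $z$. So $\sin\theta_\rho$, $\Im v_\rho$ and $|H''(p_\rho)|$ vary on it by bounded factors.

\subsection{The stochastic Hamilton--Jacobi equation}
Let $P_n(w)=\prod_{x\in X^n}(w-x)$ and $\nabla P(w)=P(w+\frac12)-P(w-\frac12)$. With $\ell_n(w)=\sum_{x\in X^n}\log(w-x)$, we have
\begin{align}\label{eq:ell}
S_n(w)=\int_{-1/2}^{1/2}\ell_n(w+r)\,\dd r\,,\qquad p_n(w)=\ell_n(w+\half)-\ell_n(w-\half)\,.
\end{align}
In particular $\nabla P_n$ has no zero in $\C^+$. For $n\ge2$, the noise in one step is measured by
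\begin{align}
Y_n(w)=\frac{nP_{n-1}(w)}{\nabla P_n(w)}\,.
\end{align}

\begin{lemma}\label{lem:moments}
For every $w\in\C^+$,
\begin{align}
\E_nY_n(w)=1\,,\qquad \E_n|Y_n(w)|^2=\frac n{n+1}\Big(1+\frac{\Im v_n(w)}{\Im w}\Big)\,.
\end{align}
In particular, $\E_n|Y_n(w)-1|^2\le\Im v_n(w)/\Im w$.
\end{lemma}

These identities are closely related to the coherence property of shifted Schur functions \cite{OO} and to the dynamical loop equations of \cite{GH}. A direct proof is in Section~\ref{pf:moments}.

Define
\begin{align}
\Psi_n(w)&=\half\big[S_n(w+\half)+S_n(w-\half)\big]+\int_{-1/2}^{1/2}H(p_n(w+r))\,\dd r\,,\\
\nu_n(w)&=\int_{-1/2}^{1/2}\Arg Y_n(w+r)\,\dd r\,.
\end{align}

\begin{lemma}\label{lem:HJ}
On $\C^+$ we have
\begin{align}\label{eq:HJ}
\Im S_{n-1}=\Im\Psi_n+\nu_n\,.
\end{align}
The function $\nu_n$ is harmonic, $|\nu_n|\le\pi$, and
\begin{align}\label{eq:noise}
|\E_n\nu_n(w)|+\E_n\nu_n(w)^2\le C\sup_{|r|\le1/2}\frac{\Im v_n(w+r)}{\Im w}\,.
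\end{align}
\end{lemma}
\begin{proof}
By \eqref{eq:ell}, the function
\begin{align}
\ell_{n-1}(w)-\half\big[\ell_n(w+\half)+\ell_n(w-\half)\big]-H(p_n(w))+\log n
\end{align}
is a logarithm of $Y_n(w)$. Each of the sets $X^n\pm\frac12$ interlaces weakly with $X^{n-1}$, and $\Arg(w-x)\in(0,\pi)$ increases with $x$. Hence $\Im\ell_n(w\pm\frac12)-\Im\ell_{n-1}(w)\in(0,\pi)$. As $\Im H\in(-\pi,0)$, our logarithm has imaginary part in $(-\pi,\pi)$, so it is the principal one. Averaging over horizontal shifts gives \eqref{eq:HJ}, and harmonicity follows.

For every $Y\ne0$,
\begin{align}
|\Arg Y|\le C|Y-1|\,,\qquad |\Arg Y-\Im Y|\le C|Y-1|^2\,.
\end{align}
Indeed, use Taylor's formula when $|Y-1|\le\frac12$, and $|\Arg Y|\le\pi$ otherwise. Now \eqref{eq:noise} follows from Lemma~\ref{lem:moments} and Jensen's inequality.
\end{proof}

\section{The bound on the logarithmic potential}\label{sec:apriori}
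In Sections~\ref{sec:disc} and~\ref{sec:step}, $M$ is a large absolute constant. The constants $C$ there do not depend on $M$, and $M$ is chosen after them.

\subsection{The discretization error}\label{sec:disc}
We first compare $\Psi_n$ with one unit of time of the limit equation.

\begin{lemma}\label{lem:disc}
Let $\xi\in\C^+$, and write $y=\Im\xi$, $p=p_n(\xi)$, $\theta=\theta_n(\xi)$, $v=v_n(\xi)$ and $\alpha=\Im v/y$. If $y\sin\theta\ge M$, then $|v|+1\le2y/M$, $\alpha\le1/M$, and
\begin{align}
|\Psi_n(\xi-v)-S_n(\xi)-L(p)|\le C\alpha\,,\qquad |\Psi_n'(\xi-v)-p|\le\frac{C\alpha}y\,.
\end{align}
\end{lemma}
\begin{proof}
The first two claims follow from \eqref{eq:ward}. On the disc $B=\{|w-\xi|\le y/2\}$, Lemma~\ref{lem:ward} and \eqref{eq:ward} give
\begin{align}\label{eq:onB}
|v_n|+1\le\frac{Cy}M\,,\qquad |p_n'|\le\frac{C\sin\theta}y\,,\qquad |v_n'|\le\frac{C\Im v}y\,.
\end{align}
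For $|w-\xi|\le y/4$ consider the holomorphic function
\begin{align}
\mathcal E(w)=\Psi_n(w-v_n(w))-S_n(w)-L(p_n(w))\,.
\end{align}
By \eqref{eq:onB}, every point at which $S_n$ or $p_n$ is evaluated below lies in $B$.

We claim that $|\mathcal E(w)|\le C\alpha$. Suppose first that $\Re v_n(w)\ge0$. Put $H_+(q)=H(q)-q/2$ and $b=v_n(w)-\frac12$. Since $p_n=S_n'$,
\begin{align}
\Psi_n(w')=S_n(w'+\half)+\int_{-1/2}^{1/2}H_+(p_n(w'+r))\,\dd r\,.
\end{align}
Also $L(p_n(w))=H_+(p_n(w))-b\,p_n(w)$. Therefore
\begin{align}
\mathcal E(w)={}&\big[S_n(w-b)-S_n(w)+b\,p_n(w)\big]\nonumber\\
&+\int_{-1/2}^{1/2}\big[H_+(p_n(w-b-\half+r))-H_+(p_n(w))\big]\,\dd r\,.
\end{align}
The first bracket is at most $C|b|^2\sin\theta/y$ in modulus. The derivative of $H_+\circ p_n$ is $(v_n-\frac12)p_n'$. On $B$ we have $|v_n-\frac12|\le|b|+C\Im v\le C|b|$, because $\Im v$ is comparable to $\Im v_n(w)=\Im b$. Hence
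\begin{align}
|\mathcal E(w)|\le C|b|(1+|b|)\frac{\sin\theta}y\,.
\end{align}
The assumption $\Re v_n(w)\ge0$ gives $|b+1|\ge\max\{|b|,\frac12\}$. So
\begin{align}
|b|(1+|b|)\le3|b||b+1|=3|H''(p_n(w))|\le C|H''(p)|\,,
\end{align}
and the claim follows from \eqref{eq:ward}. If $\Re v_n(w)<0$, the same argument applies with $H(q)+q/2$, with $b=v_n(w)+\frac12$, and with $S_n(w'-\frac12)$ in place of $S_n(w'+\frac12)$.

At $w=\xi$ the claim is the first estimate. Since $L'(q)=-qH''(q)$, we have
\begin{align}
\mathcal E'(\xi)=\big(\Psi_n'(\xi-v)-p\big)\big(1-v_n'(\xi)\big)\,.
\end{align}
Cauchy's estimate bounds the left side by $C\alpha/y$, and $|v_n'(\xi)|\le\alpha\le\frac12$. This gives the second estimate.
\end{proof}

\subsection{One step along a random characteristic}\label{sec:step}
Fix the level $k<N$. For $k\le n\le N$, run the limit equation from the random row $n$ down to level $k$, and set
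\begin{align}
u_n(z)=\Im S_{T_{n-k}\rho_n}(z)\,,\qquad \vartheta_n(z)=\theta_{T_{n-k}\rho_n}(z)\,.
\end{align}
These functions depend only on $X^n$. They are harmonic, and $\vartheta_n=-\partial_xu_n$, where $x=\Re z$. At the two ends,
\begin{align}\label{eq:ends}
u_k-u_N=\Im\Delta_k\,,\qquad \vartheta_N=\theta_k^\infty\,.
\end{align}

\begin{proposition}\label{prop:step}
Let $k<n\le N$, $z\in\C^+$ and $\eta=\Im z$. On the event $\eta\sin\vartheta_n(z)\ge M$, the increment $D=u_{n-1}(z)-u_n(z)$ satisfies
\begin{align}\label{eq:step}
|D|\le C\,,\qquad |\E_nD|+\E_nD^2\le Ca_n\,.
\end{align}
\end{proposition}
\begin{proof}
Let $t=n-k$, and let $\xi$ be the foot of the characteristic of $\rho_n$ that ends at $z$ after time $t$. Use the notation $y,p,\theta,v,\alpha$ of Lemma~\ref{lem:disc}. These quantities depend only on $X^n$, and
\begin{align}\label{eq:geom}
\theta=\vartheta_n(z)\,,\qquad y=\eta+t\Im v\,,\qquad t|H''(p)|\le\frac y{\sin\theta}\,.
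\end{align}
The last bound uses \eqref{eq:ward}. Since $y\sin\theta\ge M$, Lemma~\ref{lem:disc} applies.

\emph{Step 1: $\alpha\le a_n$.} By \eqref{eq:geom}, $\alpha\le1/t\le1$. This suffices if $n<m$. By \eqref{eq:partition},
\begin{align}
\int x^2\rho_n(x)\,\dd x-\frac{n^3}{12}=\sum_i\mu_i^n(\mu_i^n+n+1-2i)\le m^2+nm\,.
\end{align}
If $n\ge m$, then \eqref{eq:vmass} and $y\ge1$ give $\alpha\le(2m+1)/n$.

\emph{Step 2: the noise.} Let $\xi'=\xi-v=z+(t-1)v$, and let $\chi$ be the average of $|\nu_n|$ over the circle of radius $y/8$ about $\xi'$. This circle and its center stay in $\{|w-\xi|\le y/2\}$ after any horizontal shift by at most $\frac12$. Lemmas~\ref{lem:ward} and~\ref{lem:HJ} therefore give
\begin{align}\label{eq:chi}
\chi\le\pi\,,\qquad |\E_n\nu_n(\xi')|+\E_n\nu_n(\xi')^2+\E_n\chi^2\le C\alpha\,.
\end{align}
Put $\tilde p=p_{n-1}(\xi')$, $\tilde v=H'(\tilde p)$ and $\epsilon=\tilde p-p$. By \eqref{eq:HJ} and the gradient estimate for harmonic functions, $|\tilde p-\Psi_n'(\xi')|\le C\chi/y$. With Lemma~\ref{lem:disc} we obtain
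\begin{align}\label{eq:eps}
|\epsilon|\le\frac{C(\alpha+\chi)}y\le\frac{C\sin\theta}M\,.
\end{align}
So the segment from $p$ to $\tilde p$ has hyperbolic length at most $1$, and $|H''|\le C|H''(p)|$ on it. By \eqref{eq:geom} and \eqref{eq:eps},
\begin{align}
t|\tilde v-v|&\le\frac{C(\alpha+\chi)}{\sin\theta}\le\frac\eta4\,,\label{eq:shift}\\
t|H(\tilde p)-H(p)-v\epsilon|&\le\frac{C(\alpha+\chi)^2}{y\sin\theta}\le C(\alpha+\chi)^2\,.\label{eq:second}
\end{align}

\emph{Step 3: the new characteristic.} Let $z'=z-(t-1)(\tilde v-v)$. Then $|z'-z|\le\eta/4$ and $\xi'=z'+(t-1)v_{n-1}(\xi')$. By uniqueness in Lemma~\ref{lem:flow}, $\xi'$ is the foot of the characteristic of $\rho_{n-1}$ that ends at $z'$ after time $t-1$. Writing $\tilde S=S_{T_{t-1}\rho_{n-1}}$, we get
\begin{align}
\Im\tilde S(z')=\Im\big[S_{n-1}(\xi')+(t-1)L(\tilde p)\big]\,,\qquad \tilde S'(z')=\tilde p\,.
\end{align}
By Lemma~\ref{lem:ward} and \eqref{eq:eps}, $|\tilde S''|\le C\sin\theta/\eta$ on the segment from $z'$ to $z$. By \eqref{eq:shift},
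\begin{align}
|\tilde S(z)-\tilde S(z')-\tilde p\,(z-z')|\le\frac{C(\alpha+\chi)^2}{\eta\sin\theta}\le C(\alpha+\chi)^2\,.
\end{align}
Now $z-z'=(t-1)(\tilde v-v)$, and the first order terms cancel:
\begin{align}
L(\tilde p)+\tilde p\,(\tilde v-v)-L(p)=H(\tilde p)-H(p)-v\epsilon\,.
\end{align}
With \eqref{eq:second}, this yields
\begin{align}
u_{n-1}(z)=\Im\big[S_{n-1}(\xi')+(t-1)L(p)\big]+O\big((\alpha+\chi)^2\big)\,.
\end{align}
Subtract $u_n(z)=\Im[S_n(\xi)+tL(p)]$, and apply \eqref{eq:HJ} and Lemma~\ref{lem:disc}. The result is
\begin{align}
D=\nu_n(\xi')+O(\alpha+\chi^2)\,.
\end{align}
The proposition follows from $|\nu_n|\le\pi$, \eqref{eq:chi} and Step 1.
\end{proof}

\subsection{Stopping time bound}
From now on $M$ is fixed, and $M_1=6M$. It remains to show that the hypothesis of Proposition~\ref{prop:step} persists along the chain.

\begin{proof}[Proof of Theorem~\ref{thm:Delta}]
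Let $\eta=\Im z$. Going down from $N$, let $n_*$ be the first level $n$ with $\eta\sin\vartheta_n(z)<M_1$. Set $n_*=k$ if there is none. For $n>n_*$ define
\begin{align}
D_n=u_{n-1}(z)-u_n(z)\,,\qquad D_n'=\eta\big(\vartheta_{n-1}(z)-\vartheta_n(z)\big)\,,
\end{align}
and set both equal to zero for $k<n\le n_*$.

Let $n>n_*$. On the circle $|w-z|=\eta/2$, Lemma~\ref{lem:ward} gives $\Im w\cdot\sin\vartheta_n(w)\ge M_1/(2e)\ge M$. So Proposition~\ref{prop:step} applies at $z$ and at every point of this circle. By harmonicity,
\begin{align}
D_n'=-\frac2\pi\int_0^{2\pi}(u_{n-1}-u_n)\big(z+\tfrac\eta2e^{\ii\phi}\big)\cos\phi\,\dd\phi\,.
\end{align}
Hence both $D_n$ and $D_n'$ satisfy \eqref{eq:step}. It follows that
\begin{align}
\E_ne^{\pm D_n}\le e^{Ca_n}\,,\qquad \E_ne^{\pm D_n'}\le e^{Ca_n}\,.
\end{align}
Iterating from $n=k+1$ to $n=N$ and using Markov's inequality, we find that
\begin{align}
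\Big|\sum_{n=k+1}^ND_n\Big|\le s\qquad\text{and}\qquad\Big|\sum_{n=k+1}^ND_n'\Big|\le s
\end{align}
hold outside an event of probability $4e^{C\Lambda_k-s}$. The second inequality gives
\begin{align}
\eta\sin\vartheta_{n_*}(z)\ge\eta\sin\vartheta_N(z)-s\ge s\ge M_1\,,
\end{align}
which forces $n_*=k$. By \eqref{eq:ends}, the first inequality then reads $|\Im\Delta_k(z)|\le s$.
\end{proof}

\subsection{Removing the smoothing}
Let $f_k(x)=h(k,x)-h_\infty(k,x)$. Then $f_k'=\rho_k^\infty-\rho_k$, and Fubini's theorem gives
\begin{align}\label{eq:poisson}
\Im\Delta_k(E+\ii\eta)=\int\frac{\eta\,f_k(x)}{(x-E)^2+\eta^2}\,\dd x\,.
\end{align}
The next argument is a smoothing inequality of Esseen type, with the scale adapted to the local number of particles or holes.

\begin{proposition}\label{prop:smooth}
Let $1\le k<N$. Let $\mathcal G\subset\R$ be a finite deterministic set such that $\sup|f_k|\le2+\max_{\mathcal G}|f_k|$ for every pattern. Then for all $s\ge M_1$,
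\begin{align}
\PP\big[\sup|f_k|>Cs\big]\le8|\mathcal G|\,e^{C\Lambda_k-s}\,.
\end{align}
\end{proposition}
\begin{proof}
Since $|f_k|\le k$, we may assume $k>50s$. Fix $\gamma\in\mathcal G$. The continuous function $\eta\sin\theta_k^\infty(\gamma+\ii\eta)$ tends to $0$ as $\eta\to0$, and to $k$ as $\eta\to\infty$. Choose $\eta=\eta_\gamma$ where it equals $50s$. The deterministic points $z_\gamma^\pm=\gamma\pm3\eta+\ii\eta$ are within hyperbolic distance $3$ of $\gamma+\ii\eta$. Since $50e^{-3}>2$, they satisfy the hypothesis of Theorem~\ref{thm:Delta}. Outside an event of the stated probability, $|\Im\Delta_k(z_\gamma^\pm)|\le s$ for all $\gamma\in\mathcal G$ and both signs. We work on this good event.

Let $\gamma$ attain $B=\max_{\mathcal G}|f_k|$, and write $\eta=\eta_\gamma$ and $\theta=\theta_k^\infty(\gamma+\ii\eta)$. We have $\eta\min\{\theta,\pi-\theta\}\le25\pi s$, and
\begin{align}
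\theta=\int\frac{\eta\,\rho_k^\infty(x)\,\dd x}{(x-\gamma)^2+\eta^2}\,,\qquad \pi-\theta=\int\frac{\eta\,(1-\rho_k^\infty(x))\,\dd x}{(x-\gamma)^2+\eta^2}\,.
\end{align}
So one of $\rho_k^\infty$ and $1-\rho_k^\infty$ has integral at most $C_1s$ over $[\gamma-6\eta,\gamma+6\eta]$, where $C_1$ is absolute.

In the first case, $f_k'\le\rho_k^\infty$ gives
\begin{align}
f_k\ge f_k(\gamma)-C_1s\ \text{ on }[\gamma-6\eta,\gamma]\,,\qquad f_k\le f_k(\gamma)+C_1s\ \text{ on }[\gamma,\gamma+6\eta]\,.
\end{align}
In the second case, $f_k'\ge-(1-\rho_k^\infty)$ gives the same bounds with the two intervals exchanged. In both cases, $\operatorname{sgn}(f_k(\gamma))f_k\ge B-C_1s$ on one of these intervals. The midpoint of that interval is the real part of $z_\gamma^+$ or $z_\gamma^-$. The Poisson kernel at that point gives the interval mass $\frac2\pi\arctan3>\frac34$. If $B\ge C_1s$, then \eqref{eq:poisson} implies
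\begin{align}
\frac s\pi\ge\frac34(B-C_1s)-\frac14(B+2)\,.
\end{align}
Thus $B\le Cs$ in all cases.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
We have $f_N=0$. For $k<N$, choose points $\gamma_0,\dots,\gamma_k$ with $h_\infty(k,\gamma_j)=j$. Both height functions are nonincreasing with values in $[0,k]$. Hence $\sup|f_k|\le1+\max_j|f_k(\gamma_j)|$. Proposition~\ref{prop:smooth}, the first bound in \eqref{eq:Lambda}, and a union bound over $k$ give
\begin{align}
\PP\big[\max_k\sup|f_k|>Cs\big]\le N^Ce^{-s}\,,\qquad s\ge M_1\,.
\end{align}
Replace $s$ by $s+M_1+C\log N$ to conclude.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:index}]
Take $s=D\log N$ in Theorem~\ref{thm:height}. The two claims follow from $h(k,x_i^k)=i-\frac12$ and from $p_k(z)-p_k^\infty(z)=\int f_k(x)(z-x)^{-2}\,\dd x$.
\end{proof}

\section{Standard Young tableaux}\label{sec:syt}
We keep $\lambda$ fixed and let $N\to\infty$, as in the degeneration of the Gelfand--Tsetlin graph to the Young bouquet \cite{BO}. The second bound in \eqref{eq:Lambda} makes our estimate survive this limit.

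\subsection{Refinement of the lattice}\label{sec:refine}
Let $h_k^0$ be the height function of the profile $\mathbf 1_{[-k/2,k/2]}$, which corresponds to the empty partition. Adding a box to a partition moves one particle by one step. From \eqref{eq:partition} we get
\begin{align}\label{eq:hsigma}
h(k,\tfrac k2+c)=h_k^0(\tfrac k2+c)+\sigma_{\mu^k}(c)\,.
\end{align}
Define $\sigma^{N,k}$ in the same way, by
\begin{align}
h_\infty(k,\tfrac k2+c)=h_k^0(\tfrac k2+c)+\sigma^{N,k}(c)\,.
\end{align}
Both $\sigma_{\mu^k}$ and $\sigma^{N,k}$ are $1$-Lipschitz.

For an integer $r\ge1$, the profile $\rho_N(\cdot/r)$ is that of a top row with $rN$ particles. Its partition is obtained from $\lambda$ by replacing each box by an $r\times r$ square. By \eqref{eq:char}, we have $T_{rt}[\rho(\cdot/r)]=(T_t\rho)(\cdot/r)$. Theorem~\ref{thm:height} therefore shows that the height function $h^{(r)}$ of the refined pattern satisfies
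\begin{align}
r^{-1}h^{(r)}(rk,rx)\to h_\infty(k,x)\qquad\text{in probability as }r\to\infty\,.
\end{align}
This identifies $h_\infty$ with the limit shape of \cite{CKP}. For every subpartition $\mu$ of the refined partition, $\sigma_\mu$ vanishes outside $[-rm,rm]$. Consequently $\sigma^{N,k}$ vanishes outside $[-m,m]$.

The function $f_k$ is thus $1$-Lipschitz and supported in $\frac k2+[-m,m]$. We may apply Proposition~\ref{prop:smooth} with $\mathcal G=\frac k2+\{-m,\dots,m\}$. By \eqref{eq:Lambda}, for $m\ge2$, $N/(2m)\le k<N$ and $s\ge M_1$,
\begin{align}\label{eq:ssyt}
\PP\big[\sup|\sigma_{\mu^k}-\sigma^{N,k}|>Cs\big]\le m^Ce^{-s}\,.
\end{align}

\subsection{Convergence of the limit curves}
\begin{lemma}\label{lem:biane}
Let $0<\tau<1$ and $k=\lfloor\tau N\rfloor$. As $N\to\infty$, the functions $\sigma^{N,k}$ converge uniformly to a compactly supported Lipschitz function $\sigma_\tau$ satisfying \eqref{eq:biane}.
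\end{lemma}
\begin{proof}
A profile $\rho$ with height function $h_k^0+\sigma(\cdot-\frac k2)$ satisfies
\begin{align}
\exp p_\rho(\tfrac k2+\zeta)=(k+\zeta)G_\sigma(\zeta)\,.
\end{align}
In \eqref{eq:char}, take $\rho=\rho_N$, $t=N-k$, $\xi=\frac N2+\omega$ and $z=\frac k2+\zeta_N$. Since $H'(p)=\frac12+(e^p-1)^{-1}$, we obtain
\begin{align}
\zeta_N=\omega-\frac{N-k}{(N+\omega)G(\omega)-1}\,,\qquad G_{\sigma^{N,k}}(\zeta_N)=\frac{N+\omega}{k+\zeta_N}\,G(\omega)\,,
\end{align}
whenever $\omega$ and $\zeta_N$ lie in $\C^+$. Fix $\omega$ with large imaginary part. Then $\zeta_N$ tends to $\omega-(1-\tau)/G(\omega)\in\C^+$, and the right side of the second identity tends to $G(\omega)/\tau$.

The functions $\sigma^{N,k}$ are $1$-Lipschitz and supported in $[-m,m]$, so they form a precompact family. Every limit point satisfies \eqref{eq:biane}. That equation has at most one solution, so the whole sequence converges.
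\end{proof}

\subsection{Proof of Theorem~\ref{thm:syt}}
The case $j=m$ is trivial, because $\sigma_1=\sigma_\lambda$. Fix $1\le j<m$, and let $\tau=j/m$ and $k=\lfloor\tau N\rfloor$.

Let $d_\lambda$ be the number of standard tableaux of shape $\lambda$. Among semistandard tableaux with entries at most $N$, there are $d_\lambda\binom Nm$ with distinct entries, and $O_\lambda(N^{m-1})$ others. A tableau with distinct entries is a standard tableau together with an $m$-element subset of $\{1,\dots,N\}$. Hence $\mu^k$ converges in law to $\lambda^{(J)}$ as $N\to\infty$. Here $J$ is binomial with parameters $(m,\tau)$ and is independent of the standard tableau.

By \eqref{eq:ssyt} and Lemma~\ref{lem:biane},
\begin{align}
\PP\big[\sup|\sigma_{\lambda^{(J)}}-\sigma_\tau|>Cs\big]\le m^Ce^{-s}\,,\qquad s\ge M_1\,.
\end{align}
The most likely value of $J$ is $j$, so $\PP[J=j]\ge1/(m+1)$. By independence, the same bound holds for $\lambda^{(j)}$, with an extra factor $m+1$. Sum over $j$, and replace $s$ by $s+M_1+C\log m$. \qed

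\section{Appendix}
\subsection{Proof of Lemma~\ref{lem:flow}}\label{pf:flow}
Let $\bar x$ and $\varsigma^2$ be the mean and variance of $\rho/n$. Since $H'(p)=1/p+p/12+O(p^3)$, at infinity we have
\begin{align}
v_\rho(\xi)=\frac{\xi-\bar x}n-\frac\varkappa\xi+O(\xi^{-2})\,,\qquad \varkappa=\frac{\varsigma^2}n-\frac n{12}\,.
\end{align}
The function $v_\rho$ maps $\C^+$ to itself and is real at large real points. Its Nevanlinna representation is therefore
\begin{align}
v_\rho(\xi)=\frac{\xi-\bar x}n+\int\frac{\beta(\dd x)}{x-\xi}\,,
\end{align}
where $\beta$ is a compactly supported nonnegative measure of mass $\varkappa$. Taking imaginary parts proves \eqref{eq:vmass}.

With $z_1=(nz-t\bar x)/(n-t)$ and $t_1=nt/(n-t)$, the equation for $\xi$ becomes
\begin{align}\label{eq:fixed}
\xi=z_1+t_1\int\frac{\beta(\dd x)}{x-\xi}\,.
\end{align}
The right side maps $\{\Im\xi\ge\Im z_1\}$ continuously into a bounded subset of itself. Brouwer's theorem gives a solution. Every solution in $\C^+$ satisfies
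\begin{align}
t_1\int\frac{\beta(\dd x)}{|x-\xi|^2}=1-\frac{\Im z_1}{\Im\xi}<1\,.
\end{align}
Two distinct solutions $\xi_1,\xi_2$ would satisfy $t_1\int(x-\xi_1)^{-1}(x-\xi_2)^{-1}\beta(\dd x)=1$. This contradicts the Cauchy--Schwarz inequality. The same strict bound lets us apply the implicit function theorem, so $\xi(z)$ is holomorphic.

By \eqref{eq:fixed}, $\xi(z)$ continues to all large $z$, is real for real $z$, and equals $z_1+O(1/z)$. Thus $p_\rho(\xi(z))$ maps $\C^+$ into $\Sigma$, is real at large real points, and behaves like $(n-t)/z$ at infinity. It is the Cauchy transform of a compactly supported measure of mass $n-t$. By Stieltjes inversion, this measure has a density with values in $[0,1]$, which is $T_t\rho$.

Finally, write $p=p_\rho(\xi)$ and $v=H'(p)$. Then
\begin{align}
\dd\big[S_\rho(\xi)+tL(p)\big]=p\,\dd\xi-tp\,\dd v=p\,\dd z\,.
\end{align}
So the two sides of \eqref{eq:action} differ by a constant. As $z\to\ii\infty$ we have $\Im H(p)\to-\pi/2$ and $pv\to1$. Both sides then tend to $(n-t)\pi/2$, and the constant is zero. \qed

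\subsection{Proof of Lemma~\ref{lem:moments}}\label{pf:moments}
List $X=X^n$ as $x_1<\dots<x_n$, and let $V(y_1,\dots,y_q)=\det(y_i^{\,j-1})$. For $r\ge0$ we claim that
\begin{align}\label{eq:vandermonde}
\nabla_{w_1}\cdots\nabla_{w_r}V(X,w_1,\dots,w_r)=(n+r-1)!\sum_{X'\prec X}V(X',w_1,\dots,w_r)\,.
\end{align}
The left side is a determinant with columns indexed by the monomials $e_j(y)=y^j$, $0\le j<n+r$. Its rows are $e_j(x_i)$ and $\nabla e_j(w_l)$. For $i<n$, replace row $i+1$ by the difference
\begin{align}
e_j(x_{i+1})-e_j(x_i)=\sum_{x'}\nabla e_j(x')\,,
\end{align}
where $x'$ runs over $x_i+\frac12,\dots,x_{i+1}-\frac12$. The first column becomes $(1,0,\dots,0)$. The polynomial $\nabla e_j$ has degree $j-1$ and leading coefficient $j$. Expanding by multilinearity gives \eqref{eq:vandermonde}.

The case $r=0$ shows by induction that the number of patterns below $X$ is $V(X)/\prod_{j<n}j!$. This proves \eqref{eq:chain}. The case $r=1$ gives $\E_nP_{n-1}=\nabla P_n/n$, which is the first identity. The case $r=2$ gives
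\begin{align}
(w_2-w_1)\,\E_n\big[P_{n-1}(w_1)P_{n-1}(w_2)\big]=\frac{\nabla_{w_1}\nabla_{w_2}\big[(w_2-w_1)P_n(w_1)P_n(w_2)\big]}{n(n+1)}\,.
\end{align}
By \eqref{eq:ell}, $v_n$ is the rational function
\begin{align}
v_n(w)=\frac{P_n(w+\frac12)+P_n(w-\frac12)}{2\nabla P_n(w)}\,,
\end{align}
which has real coefficients. Hence $\nabla(wP_n)=(w+v_n)\nabla P_n$, and
\begin{align}
\E_n\big[Y_n(w_1)Y_n(w_2)\big]=\frac n{n+1}\Big(1+\frac{v_n(w_2)-v_n(w_1)}{w_2-w_1}\Big)\,.
\end{align}
Taking $w_1=w$ and $w_2=\bar w$ gives the second identity. \qed

\subsection{Proof of Proposition~\ref{prop:sharp}}
We use the lower bound in the rigidity theorem of Dai and Lu \cite{DL} for the Jacobi unitary ensemble. Let $y_1,\dots,y_n\in[0,1]$ have density proportional to $V(y)^2$, and let $F$ be the distribution function of the arcsine law on $[0,1]$. Then there is $c'>0$ such that, with probability tending to one,
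\begin{align}\label{eq:DL}
\sup_x\big|\#\{i:y_i\le x\}-nF(x)\big|\ge c'\log n\,.
\end{align}

Let the top row consist of two blocks of $n$ consecutive points. After a translation, their centers are $0$ and an integer $R>n$. For $1\le j\le n$, row $n+j$ has $j$ forced points on each side. Its other $n-j$ points form, as $j$ varies, an inverted Gelfand--Tsetlin pattern based on $X^n$. The numbers of completions of $X^n$ above and below are therefore both proportional to $V(X^n)$. So $X^n$ has law proportional to $V(X^n)^2$ on the $R$ sites between $0$ and $R$. For fixed $n$, as $R\to\infty$, the set $X^n/R$ converges in law to $\{y_1,\dots,y_n\}$.

In \eqref{eq:char} take $t=n$, $\xi=R\omega$ and $z=R\zeta$, where $\Im\omega$ is large and fixed. As $R\to\infty$,
\begin{align}
Rp_N(R\omega)\to\frac{n(2\omega-1)}{\omega(\omega-1)}\,,\qquad \zeta\to\zeta_0=\frac{\omega^2}{2\omega-1}\,.
\end{align}
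The first limit equals $n/\sqrt{\zeta_0(\zeta_0-1)}$, which is $n$ times the Cauchy transform of the arcsine law. Hence $h_\infty(n,Rx)\to n(1-F(x))$, uniformly in $x$ because $F$ is continuous. Also, $h(n,x)$ differs by at most $1$ from the number of points of $X^n$ to the right of $x$. Choosing $R=R(n)$ large enough, the proposition follows from \eqref{eq:DL}. \qed

\end{document}
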